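\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\K}{\mathcal K}
\newcommand{\A}{\mathcal A}
\newcommand{\N}{\mathcal N}
\newcommand{\m}{\mathbf m}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\re}{\operatorname{Re}}
\let\D\partial
\let\e\varepsilon

\begin{document}

\title[Virasoro flows and large degree asymptotics]{Virasoro flows and large degree asymptotics for curve counting in flag varieties and del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the large degree asymptotics, to all orders, of the numbers of rational curves in an arbitrary flag variety $G/P$ and of the numbers of curves of any fixed genus on an arbitrary del Pezzo surface. For these varieties this answers questions of Tian--Wei and Zinger. The proof rests on an evolution equation, assembled from the genus zero Virasoro flows, that carries the Gromov--Witten potential across the boundary of its domain of convergence.
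\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and preliminaries}

Counts of surfaces of fixed genus $g$ and large size tend to forget what exactly is being counted. Typically one finds
\begin{itemize}
\item an exponential growth rate that does not depend on $g$,
\item a power correction whose exponent is linear in $g$ with slope $5/2$,
\item a constant factor governed by the first Painlev\'e equation.
\end{itemize}
Rooted maps are the classical example \cite{BC}, \cite{GLM}. Di Francesco and Itzykson \cite{DI} predicted that plane algebraic curves grow in the same way, and this is now known.

\begin{theorem}[Tian--Wei \cite{TW} for $g\le1$, Guo--Tian--Xu \cite{GTX} for $g\ge2$]
The number $N_{g,d}$ of plane curves of genus $g$ and degree $d$ through $3d-1+g$ general points satisfies
$N_{g,d}/(3d-1+g)!\sim a_g\,b^d\,d^{\frac52(g-1)-1}$ as $d\to\infty$.
\end{theorem}

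Tian and Wei \cite[Section 1]{TW} conjectured a similar expansion for a general target, when the degree and the numbers of incidence conditions grow proportionally. Zinger \cite[Section 2.1]{Zi} asked whether the growth rate exists in this regime, and raised separately the case of blown up planes. For the latter, the genus zero counts were known up to an exponential factor \cite{IKS}. The analysis of the plane starts from the fact that its WDVV equation is a single ODE, equivalent to a recursion with positive coefficients. In general one faces an overdetermined system of PDEs with coefficients of both signs.

We get around this by a method that resembles that of Kazarian and Zograf \cite{KZ} for counting dessins d'enfants. They add up the Virasoro constraints into one evolution equation, and pass to a double cover on which the contribution of each genus becomes a Laurent polynomial. Below, one combination of the genus zero Virasoro flows turns out to be regular at the singularity of the potential. It produces a double cover, on which the contribution of each genus has a pole that can be computed.

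Throughout, $X$ is either a flag variety $G/P$ of dimension $D\ge2$, or a general del Pezzo surface ($D=2$). Put $V=H^*(X,\C)$, with Poincar\'e pairing $(\,,)$, and let $a^{[j]}$ be the component of $a\in V$ of codimension $j$. Fix a primitive ample class $H$ and write $d=H\cdot\beta$ for $\beta\in H_2(X,\Z)$.

\begin{definition}
For a flag variety, $\K^j$ is the cone spanned by the Schubert classes of codimension $j$. For a del Pezzo surface, $\K^0=\R_+1$, $\K^1$ is the nef cone and $\K^2=\R_+\pt$. We put $\K=\bigoplus\K^j$. The {\em basic classes} $\phi_\alpha$ are the Schubert classes of codimension $|\alpha|\ge2$, respectively the class $\pt$.
\end{definition}

The genus zero invariants of a flag variety count rational curves meeting general translates of Schubert varieties \cite{FP}. The genus $g$ invariant $N_{g,\beta}$ of a del Pezzo surface counts irreducible curves through $c_1\cdot\beta-1+g$ general points \cite{GP}, \cite[Section 4]{Va}. For $t=t_0+\tau+\sum t_\alpha\phi_\alpha$ with $\tau\in H^2$, consider the generating functions
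\[
\Phi_g(t)=\sum_{\beta\ne0}\sum_{n}\Big\langle\prod\phi_\alpha^{\,n_\alpha}\Big\rangle_{g,\beta}\,e^{\tau\cdot\beta}\prod\frac{t_\alpha^{n_\alpha}}{n_\alpha!}\,,
\]
where exponents inside the brackets denote repeated insertions. We write $\Phi=\Phi_0=\sum_m w_m$, where $m=(\beta,n)$. The dimension constraint gives $|m|=O(d)$. Put $F=\frac16\int t^3+\Phi$ and $F(a,b,c)=\D_a\D_b\D_cF$. The quantum product is defined by $(a*b,c)=F(a,b,c)$, and $C_a$ is the operator $a*$. Subscripts $H$ denote derivatives along $H$. A point $t$ is {\em positive} if it is real and all $t_\alpha>0$. In the coordinates $y=(\tau,\log t_\alpha)$, the term $w_m$ is a nonnegative multiple of $e^{m\cdot y}$.

\begin{lemma}\label{pos}
Let $t$ be a positive point.
\begin{enumerate}[(i)]
\item Any iterated derivative of $\Phi$ along nonzero elements of $\K^1,\dots,\K^D$ is positive. For $0\ne x\in\K^1$, the number $x\cdot\beta$ is unbounded on the support of $\Phi$. For a flag variety, $\langle H^2,\dots,H^2\rangle_{0,\beta}>0$ if $\beta$ is the class of a Schubert curve.
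\item The sum $\sum_{H\cdot\beta=d}w_m$ grows at most exponentially in $d$.
\item If $\Phi$ converges near $t$ and $c$ is large, then $C_H+c$ preserves $\K$, and a power of it maps $\K\setminus0$ to the interior of $\K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For a blown up plane, use the multiples of the class of a line. In a flag variety, every finite set lies in a translate of the big cell, hence on an irreducible rational curve. So for each $k\ge2$, some component of some $\overline M_{0,k}(X,\beta)$ dominates $X^k$ and has a general member that is birational onto its image. By Kleiman's theorem, the locus where the marked points go to general translates of given proper Schubert varieties has the expected dimension. It is generically finite over its image in the Chow variety. The insertion $H^2$ is the pull-back of an ample class from the Chow variety, so adding the right number of these insertions gives a positive invariant. With no marked points, the same argument applies to the class of any irreducible rational curve. This covers Schubert curves, and also curves through many points of a given divisor and one point outside it.

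(ii) We may replace $H$ by a very ample multiple, and by positivity it suffices to estimate $\sum_{H\cdot\beta=d}\langle H^{k_1},\dots,H^{k_n}\rangle_{0,\beta}$. The curves counted are isolated solutions of a system whose unknowns are a tuple of binary forms of degree $d$ and $n$ points of $\PP^1$. The $i$th incidence condition gives $k_i$ equations, linear in the forms and of degree $d$ in the $i$th point. Three hyperplane conditions fix the parametrization, and equations of bounded degree force the curve into $X$. The multihomogeneous B\'ezout bound is $C^d(Dd)^n$. It remains to divide by $n!$ and sum.

(iii) For a flag variety, all terms of $C_H$ have nonnegative matrices. On a del Pezzo surface, each $\beta$ in the support is nef or is a $(-1)$-curve $\Gamma$. So the only terms that may not preserve $\K$ are positive multiples of $x\mapsto(x\cdot\Gamma)\Gamma$, and these do so after a large multiple of the identity is added. In both cases $C_H+c$ is the sum of an operator preserving $\K$ and the operator $x\mapsto x+H\cup x+c'(x,1)1$, where $c'=F(H,\pt,\pt)>0$. Iterating the latter on $x\in\K\setminus0$ produces $\pt$, then $1$, and then all the $H^j$, which are interior to $\K^j$.
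\end{proof}

Define
\[
f(y)=\limsup_{d\to\infty}\frac1d\log\sum_{H\cdot\beta=d}w_m .
\]
This function is convex, is nondecreasing in each $t_\alpha$ and in nef directions, and satisfies $f(y+sH)=f(y)+s$. The series $\Phi$ is holomorphic in the domain $\Omega$ of those $t$ for which $\re\tau=\tau'$ and $|t_\alpha|\le t'_\alpha$ for some positive $t'$ with $f(t')<0$.

In Section 2 we show that $\Phi$ has a branch point of order $5/2$ along $f=0$. The genus zero asymptotics is stated in Section 3 and proved in Section 4. Section 5 treats higher genus. There the result is unconditional for del Pezzo surfaces, whereas for flag varieties it depends on two hypotheses that we do not verify.

\section{Virasoro flows and the evolution equation}

\subsection{The leading eigenvalue}

Define the symmetric operator $S(t)$ by $(Sa,b)=\D_a\D_bF$, so that $S(t)1=t$ and $\D_aS=C_a$. Let $\mu$ act as $j-D/2$ in codimension $j$. Let $E=c_1+\sum_j(1-j)t^{[j]}$ be the Euler field and put $U=C_E$. The dimension constraint $E\Phi=(3-D)\Phi$ shows that $f$ is $E$-invariant and that
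\begin{equation}\label{US}
U=c_1\cup{}+S+[S,\mu].
\end{equation}
In other words, $(Ua,b)=(c_1a,b)+(i+j+1-D)(Sa,b)$ for $a,b$ of codimensions $i,j$.

The quantum powers of $E$ span half of the Virasoro algebra \cite{DZ}, \cite{HM}. By \eqref{US}, their flows $\dot S=U^k$ are autonomous polynomial systems on the space of all symmetric operators. Our evolution equation is
\begin{equation}\label{evo}
\dot S=P,
\end{equation}
where $P$ is the combination of the $U^k$ that projects onto one particular eigenline of $U$. We first choose this line.

Let $t\in\Omega$ be positive. By Lemma \ref{pos}(iii) and the Perron--Frobenius theorem for cones, $C_H$ has a simple eigenvalue $L$ with an eigenvector $v$ interior to $\K$, and all other eigenvalues have smaller real part.\footnote{For small quantum cohomology, Perron--Frobenius theory is a standard tool in the study of Property $\mathcal O$; see \cite{GGI}, \cite{CL}, \cite{HKLY}.} Normalize $(v,1)=1$. Since all $C_a$ commute, $a*v=\lambda(a)v$, where $\lambda=(v,\cdot)$ is a character of the quantum product. Note that $(v,v)>0$ and $L=\lambda(H)>0$. Put
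\[
u=\lambda(E),\qquad \psi=v/\sqrt{(v,v)},\qquad \e=(\psi,1),\qquad P=(\psi,\cdot)\,\psi=C_{\e\psi}.
\]
The variable $t_0$ only adds a scalar to $S$ and $U$, and we set $t_0=0$ in all estimates.

\begin{lemma}\label{gap}
The eigenvalue $u$ and the gap $u-\max\re\operatorname{Spec}(U|_{v^\perp})$ are positive and increase in the direction $H$.
\end{lemma}

\begin{proof}
We have $\D_HU=C_H+[C_H,\mu]$, and therefore $\D_Hu=(\D_HU\,\psi,\psi)=L$. On the ray $t-sH$, the multiplicities of the eigenvalues of $U$ are locally constant outside a discrete set. There let $x$ be an eigenvalue, with spectral projector $\Pi$. As $\Pi$ commutes with $C_H$, we get $\D_Hx=\operatorname{tr}(\Pi C_H)/\operatorname{tr}\Pi$. This has real part less than $L$ unless $\Pi=P$. Hence $u$ and the gap, being continuous, increase strictly. Both tend to $0$ as $s\to\infty$, because $U$ tends to the nilpotent operator $E\cup$.
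\end{proof}

\subsection{A priori estimates}

Write $A\lesssim B$ if $A\le Ce^{C|y|}B$ with $C$ depending only on $X$ and $H$.

\begin{lemma}\label{est}
At positive points of $\Omega$, and for all effective $\beta$,
\[
\|v\|\lesssim L\lesssim\lambda(\pt),\qquad dL\lesssim\beta\cdot v^{[1]},\qquad \Phi_{HHH}\lesssim L,\qquad \Phi_{HH}\lesssim1 .
\]
\end{lemma}

\begin{proof}
Clearly $\|v^{[D-1]}\|\lesssim L$. Since $0<u=\lambda(c_1)-\sum(|\alpha|-1)t_\alpha\lambda(\phi_\alpha)$, we have $\lambda(\phi_\alpha)\lesssim L$. Also $\lambda(\pt)^2=F(\pt,\pt,v)\ge F(\pt,\pt,\pt)\gtrsim1$, so that $1\lesssim L$. Thus $\|v\|\lesssim L$.

Next we use the identity $u^2=F(E,E,v)$. The second derivative along the constant vector $E$ multiplies a monomial $e^{\tau\cdot\beta}t^n$ of $\D_v\Phi$ by
\[
k^2-\sum(|\alpha|-1)^2n_\alpha,\qquad k=c_1\cdot\beta-\sum(|\alpha|-1)n_\alpha .
\]
Here $k$ is bounded by the dimension constraint, and $c_1$ is ample. So the factor is at most $-cd$, with $c>0$, for all but finitely many monomials. These monomials and the classical term $\int E^2v$ are $\lesssim L$ in absolute value. Hence $\D_H\D_v\Phi\lesssim L$. By \eqref{US}, $uL=(Uv,H)\lesssim L$, that is, $u\lesssim1$.

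Now \eqref{US} and Lemma \ref{pos}(i) give
$u\lambda(\pt)=(Uv,\pt)\ge\D_{v^{[D-1]}}\D_\pt\Phi\gtrsim L$, so $\lambda(\pt)\gtrsim L$. Let $\Gamma$ be one of the finitely many curves generating the Mori cone. All terms of $(Uv,\Gamma)$ are nonnegative, except the term $\beta=\Gamma$ when $\Gamma$ is a $(-1)$-curve. Therefore
\[
u\lambda(\Gamma)\ge(c_1\cdot\Gamma)\lambda(\pt)-e^{\tau\cdot\Gamma}\lambda(\Gamma).
\]
So $\lambda(\Gamma)\gtrsim L$, which is the second estimate. The third follows from
$L^2=F(H,H,v)\ge\D_{v^{[1]}}\Phi_{HH}\gtrsim L\,\Phi_{HHH}$. Finally, since $L=\D_Hu$,
\[
(1-e^{-1})\Phi_{HH}(t)\le\int_0^1\Phi_{HHH}(t-sH)\,ds\lesssim u(t)-u(t-H)\lesssim1.\qedhere
\]
\end{proof}

By monotone convergence, the last estimate holds whenever $f\le0$. In particular,
\begin{equation}\label{poly}
w_m(y)\le Ce^{C|y|}\qquad\text{for all $m$, if } f(y)\le0.
\end{equation}
As $d$ is unbounded on the support, it follows that $f>-\infty$.

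\subsection{The double cover}

Fix a positive point $t^*$ with $f(t^*)=0$, and put $t_s=t^*-sH$. By Lemma \ref{est}, the series $S$ converges at $t^*$ to an operator $S^*$. By Lemma \ref{gap}, $u$ remains a simple eigenvalue in the limit. So $u,\psi,\e,P$ are holomorphic functions of a symmetric operator $S$ near $S^*$, and \eqref{evo} defines a holomorphic vector field $Y$ there. Lemma \ref{est} shows that at $S^*$ the numbers $(\psi,H)$ and $(\psi,\pt)$ are positive and $\psi^{[1]}$ is ample. Differentiating $U\psi=u\psi$ along $Y$ and using $(\psi,\mu\psi)=0$, we get
\begin{equation}\label{dpsi}
Yu=1,\qquad (U-u)\,Y\psi=\mu\psi .
\end{equation}

\begin{theorem}\label{fold}
The function $f$ is real analytic. Let $\ell\in V$ be its gradient, $df=(\ell,\cdot)$. There is a germ of a complex manifold $M\ni S^*$, tangent to $Y$, with the following properties.
\begin{enumerate}[(i)]
\item The map $M\to V$, $S\mapsto S1$, is a double cover ramified along $\e=0$ and branched over $f=0$. One of its sheets over $\Omega$ is $S(t)$. The function $T=-Y\e$ is positive at $S^*$, and on $M$
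\[
\e^2=-2T(\psi,H)f\cdot(1+O(\e)),\qquad \psi=(\psi,H)\,\ell+O(\e).
\]
\item We have
\begin{equation}\label{third}
F(a,b,c)=\e^{-1}(\psi,a)(\psi,b)(\psi,c)+F'(a,b,c),
\end{equation}
where the trilinear form $F'$ is holomorphic on $M$ and vanishes if one of its arguments is $\psi$.
\item $\re f(y+i\theta)\le f(y)$ for real $y$ and small real $\theta$.
\item At positive points, $\ell^{[1]}$ is ample and $(\ell,x)>0$ for $0\ne x\in\K^j$, $j\ge1$.
\end{enumerate}
\end{theorem}

\begin{proof}
{\em Step 1: construction of $M$.} At positive points of $\Omega$, the field $Y$ is the image of the field $\e\psi$ under $S$. Since $\e\psi\in\K$, its backward flow decreases every $w_m$. So the backward trajectory of $t_s$ stays positive and inside $\Omega$ for a time $\delta$ that does not depend on small $s>0$. Let $s\to0$. By dominated convergence, the points $t(\sigma)=(e^{-\sigma Y}S^*)1$ satisfy $S(t(\sigma))=e^{-\sigma Y}S^*$ for $0\le\sigma\le\delta$, and $\e\ge0$ along this curve. If $\e$ vanished on an interval, then $t(\sigma)$ would be constant there while $S(t(\sigma))$ moves, which is absurd. As $\psi^{[1]}$ is ample, we conclude that $t(\sigma)\in\Omega$ for $\sigma>0$.

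Let $M$ be the image under $e^{\delta Y}\circ S$ of a small ball around $t(\delta)$. For small $s>0$, it coincides with $S(\Omega)$ near $S(t_s)$. By analytic continuation, each tangent space of $M$ contains $P$ and consists of operators having $\psi$ as an eigenvector. Thus $TM=\C P\oplus\mathcal T$, where $\mathcal T$ consists of the tangent vectors that kill $\psi$. The differential of $S\mapsto S1$ sends $P$ to $\e\psi$ and $\mathcal T$ to $\psi^\perp$.

{\em Step 2: the map $\mathcal T\to\psi^\perp$ is invertible at $S^*$.} It suffices to show that $C_a(t_s)$ stays bounded for bounded real $a\in\ker\lambda$. Put $m(a)=\beta\cdot a^{[1]}+\sum n_\alpha a_\alpha/t_\alpha$. Since $\sum w_md^2$ is bounded, on the ray $t_s$ we have
\[
F(a,b,c)=\sum w_m\,m(a)m(b)m(c)+O(\|a\|\|b\|\|c\|).
\]
Suppose that $\lambda(a)=0$ and $a^{[0]}=0$. Then $F(a,a,v)=\lambda(a)^2=0$. By Lemma \ref{est}, $m(v)\ge cdL$ and $\|v\|=O(L)$. Hence
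\begin{equation}\label{var}
\sum w_m(t_s)\,d\,m(a)^2=O(\|a\|^2).
\end{equation}
By the Cauchy--Schwarz inequality, $F(a,b,\cdot)$ is bounded for two such vectors $a,b$. The remaining direction in $\ker\lambda$ is $1-H/L$, and multiplication by it is bounded because $\Phi_{HHH}=O(L)$. Since also $a*\psi=0$ for $a\in\ker\lambda$, the claim follows.

Inverting the differential now gives \eqref{third}, and shows that the Jacobian of $S\mapsto S1$ is $\e$ times a unit. By Pringsheim's theorem, $\Phi_{HH}(t_s)$ is singular at $s=0$. Therefore $\e(S^*)=0$.

{\em Step 3: $Y\e\ne0$ at $S^*$.} On the ray, $L=(\psi,H)/\e$ tends to infinity. It is comparable to the monotone function $\Phi_{HHH}$, by Lemma \ref{est} and because $L\le\|C_H\|$. Put $\omega=u(S^*)-u(t_s)=\int_0^sL$. Then $s=O(\omega\e)$. By \eqref{third}, $C_H=LP+O(1)$, and integration gives
\[
S(t_s)=S^*-\omega P(S^*)+O(\omega^2+\omega\e).
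\]
Suppose that $Y\e=0$ at $S^*$. Then $\e=O(\omega^2)$.

Let $a$ be a fixed real vector with $a^{[0]}=0$ and $(\psi(S^*),a)=0$. Apply \eqref{var} to $a-\lambda(a)H/L$, which tends to $a$. Fatou's lemma shows that $\sum w_m(t^*)\,d\,m(a)^2$ converges. Applying Cauchy--Schwarz to the tails of this series, we find
\[
F(a,H,H)(t_s)=o\big(\Phi_{HHH}^{1/2}\big)=o(\e^{-1/2}).
\]
By \eqref{third}, $(\psi,a)=o(\e^{1/2})=o(\omega)$, and so $(Y\psi,a)=0$ at $S^*$. These vectors $a$, together with $1$, span $\psi^\perp$. Since $(Y\psi,1)=0$ by assumption and $(Y\psi,\psi)=0$, we get $Y\psi=0$. Then \eqref{dpsi} gives $\mu\psi=0$, contradicting $(\psi,\pt)>0$.

{\em Step 4: conclusion.} The critical set $\e=0$ is smooth, and the kernel $\C P$ is transversal to it. So $S\mapsto S1$ is a fold. Its branch locus is a smooth hypersurface with conormal $\psi$, and can be written as $\tilde f=0$ with $\D_H\tilde f=1$. This hypersurface misses $\Omega$, because $F(H,H,H)$ is unbounded near it on both sheets. By Pringsheim's theorem it contains the nearby positive points with $f=0$. Hence $\tilde f=f$ at positive points.

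The point $y+i\theta-f(y+i\theta)H$ lies on the branch locus, hence outside $\Omega$, which gives (iii). We have $T>0$ because $\e\ge0$ on the backward trajectory. The formula for $\e^2$ follows from $Yf=\e(\ell,\psi)=\e/(\psi,H)+O(\e^2)$.

It remains to prove the inequalities in (iv). Let $\xi$ be $\D/\D\log t_\alpha$ or a nonzero nef direction. On a line parallel to $\xi$, the function $f$ is convex, nondecreasing and analytic. If its derivative vanishes somewhere, it is constant. Then \eqref{poly} bounds $m\cdot\xi$ on the support, contrary to Lemma \ref{pos}(i).
\end{proof}

\begin{remark}
For the plane, Tian and Wei \cite{TW} cross the singularity by changing the time variable in the WDVV equation. Equation \eqref{evo} plays that role here.
\end{remark}

\section{Large degree asymptotics}

\begin{definition}
A list of nonzero classes $\gamma_i\in\K^{j_i}$, $i=1,\dots,k$, with $j_i\ge2$ and $j_1=2$, is {\em admissible} if
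\begin{enumerate}[(a)]
\item every basic class occurs in some $\gamma_i$;
\item the list contains an interior point of $\K^2$ and, if $D\ge3$, an interior point of $\K^{D-1}$.
\end{enumerate}
\end{definition}

For a del Pezzo surface we take the single class $\pt$. For a flag variety one may take $H^2,\dots,H^D$ together with any Schubert classes, or any basis chosen in the interiors of the cones $\K^j$, $j\ge2$. The basic classes alone form an admissible list if $b_2(X)=b_4(X)=1$.

Given $\m=(\beta,n_2,\dots,n_k)$, define $n_1$ by the dimension constraint
\[
\sum(j_i-1)n_i=c_1\cdot\beta+(D-3)(1-g),
\]
and put
\[
I_g(\m)=\frac{\langle\gamma_1^{\,n_1}\cdots\gamma_k^{\,n_k}\rangle_{g,\beta}}{n_1!\cdots n_k!}\,.
\]
Thus $\m$ runs over a lattice of rank $r+1$, where $r=b_2(X)+k-2$. Let $\mathcal C$ be the interior of the recession cone of the closed convex hull of $\{\m:I_0(\m)\ne0\}$.

\begin{theorem}\label{main}
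Let $X$ be a flag variety of dimension at least $2$ or a del Pezzo surface, with an admissible list of classes. Then $\mathcal C$ is nonempty, and there are real analytic functions $h$, $A>0$, $B>0$ on $\mathcal C$, homogeneous of degrees $1$, $-1-r/2$ and $5/2$ respectively, such that
\[
I_0(\m)\sim\frac{2}{\sqrt\pi}\,\frac{A(\m)}{B(\m)}\,e^{h(\m)}\Big(1+\sum_{j\ge1}e_j(\m)\Big),\qquad \m\to\infty .
\]
Here $e_j$ is homogeneous of degree $-j$. The asymptotic expansion is uniform when $\m/d$ stays in a compact subset of $\mathcal C$.
\end{theorem}

The functions $h,A,B$ are given by \eqref{hAB} below.

\begin{remark}
Let us compare this with the questions quoted in Section 1.
\begin{enumerate}[(i)]
\item For sequences with limiting direction in $\mathcal C$, Theorem \ref{main} gives the genus zero expansion conjectured in \cite{TW}, with exponent $-(7+r)/2$. In particular $I_0(\m)^{1/d}$ has a nonzero limit, cf.\ \cite{Zi}.
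\item The cone $\mathcal C$ cannot be replaced by a larger open cone. Along a sequence with limiting direction outside its closure, $I_0$ is eventually zero. We make no claim about boundary directions or about lists that are not admissible.
\item The proof uses neither semisimplicity of quantum cohomology nor generation of $H^*(X)$ by divisors.
\end{enumerate}
\end{remark}

\section{Proof of the asymptotic formula}

Theorem \ref{fold} describes $\Phi$ near a positive boundary point $t^*$, with coordinates $y^*$. We must show that the other points of the torus through $t^*$ do not contribute, and that the saddle point is nondegenerate.

For real $\theta=(\theta_\tau,\theta_\alpha)$, let $t^\theta$ be the point with coordinates $y^*+i\theta$. Put $\ell=\ell(t^*)$ and define $\ell^\theta\in V$ by
\[
(\ell^\theta,1)=0,\qquad(\ell^\theta,x)=(\ell,x)\ \ (x\in H^2),\qquad(\ell^\theta,\phi_\alpha)=e^{-i\theta_\alpha}(\ell,\phi_\alpha).
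\]
Then $(\ell^\theta,H)=1$, and $\N^\theta=(\ell^\theta)^\perp$ is the complex tangent space to the boundary of $\Omega$ at $t^\theta$. It contains $E$. In the coordinates $t=t^\theta-sH+w$, $w\in\N^\theta$, we have
\begin{equation}\label{bdry}
f(\re y)=-\re s+O(|w|^2).
\end{equation}

\subsection{Analytic continuation}

\begin{lemma}\label{cont}
For $a,b\in\N^\theta$, the limit $Q^\theta(a,b)=\lim_{s\downarrow0}F(a,b,\ell^\theta)(t^\theta-sH)$ exists. If the form $Q^\theta$ is nonzero, then $\Phi$ extends holomorphically to a neighborhood of $t^\theta$.
\end{lemma}

\begin{proof}
We work in the region $0<s<c$, $|w|^2<cs$, decreasing $c$ finitely many times. By \eqref{bdry}, positivity and Theorem \ref{fold}, all third derivatives of $F$ are $O(s^{-1/2})$ there. By Cauchy's estimate, each further derivative along $\N^\theta$ costs a factor $s^{-1/2}$.

Let $a,b\in\N^\theta$ and $x\in V$. Then $\D_H^2F(a,b,x)=\D_a\D_bF(H,H,x)=O(s^{-3/2})$. Integrating twice in $s$, we see that $F(a,b,x)$ has a limit as $(s,w)\to0$ in the region. Similarly $\D_HF(a,H,H)=O(s^{-1})$, so $F(a,H,H)=O(|\log s|)$.

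Choose $a$ with $Q^\theta(a,a)\ne0$. The WDVV equation $(a*a,H*H)=(a*H,a*H)$ has the form
\begin{equation}\label{CK}
F(a,a,\ell^\theta)\,F_{HHH}=\mathcal G,
\end{equation}
where $\mathcal G$ is a quadratic polynomial in the third derivatives having at least one argument in $\N^\theta$. Hence $F_{HHH}=O(\log^2s)$. Then $\D_HF(b,H,H)=O(s^{-1/2}\log^2s)$ is integrable, so $F(b,H,H)$ has a limit for all $b\in\N^\theta$. By \eqref{CK}, so does $F_{HHH}$.

We finish by the argument of Zerner and Tsuno, cf.\ \cite{Ts}. Subtract from $F$ a cubic polynomial so that all third derivatives tend to zero. Equation \eqref{CK} then expresses $F_{HHH}$ as a function of the other third derivatives, holomorphic near the origin. By the Cauchy--Kovalevskaya theorem, there is $\rho>0$ such that all sufficiently small Cauchy data on the unit ball of $\N^\theta$ give solutions on the ball of radius $\rho$ in $V$.

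Put $\varrho=2s\|H\|/\rho$ and consider $x\mapsto\varrho^{-3}F(t^\theta-sH+\varrho x)$ minus its quadratic Taylor polynomial. This function satisfies the same equation, and its Cauchy data tend to zero with $s$. For small $s$, therefore, $F$ extends to the ball of radius $2s\|H\|$ around $t^\theta-sH$, which contains $t^\theta$.
\end{proof}

\subsection{Master identity}

Let $\A$ be the space of those $\theta$ for which $\theta_\alpha=0$ when $|\alpha|=2$, and all $\theta_\alpha$ with $|\alpha|=D-1$ are equal.

\begin{lemma}\label{master}
For $\theta\in\A$ there are uniformly bounded vectors $a,b\in\N^\theta$ such that
\begin{equation}\label{mi}
F(a,b,\ell^\theta)(t^\theta-sH)=q(\theta)\Big(1-\sum_jp_j\,e^{ik_j(\theta)-sd_j}\Big),\qquad s>0.
\end{equation}
Here $|q(\theta)|$ is a positive constant, $p_j>0$, $\sum p_j=1$, $d_j\ge0$, and the $k_j$ generate the lattice of integral linear forms on $\A$.
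\end{lemma}

\begin{proof}
Let $D\ge3$, and write $\ell_j=(\ell^\theta)^{[j]}$, so that $\ell_D=0$. Take $a=E$ and $b=\ell_1-\ell_{D-1}$, which is orthogonal to $\ell^\theta$. When we expand $(U\ell^\theta,b)$ by \eqref{US}, the two terms $(S\ell_1,\ell_{D-1})$ cancel. What remains is
\[
(c_1\ell_{D-2},\ell_1)-(c_1\ell_0,\ell_{D-1})-\sum_{j=2}^{D-1}j\,(S\ell_j,\ell_{D-1})-\sum_{j=0}^{D-3}(D-2-j)(S\ell_j,\ell_1).
\]
Call the first term $q(\theta)$. By Theorem \ref{fold}(iv) and the definition of $\A$, it is a positive number times a character of $\theta$. Each subtracted term is a sum of such products, multiplied by factors $e^{-sd}$.

The classical part of the last sum contributes the form $\theta_\alpha-\theta_{\alpha'}$ whenever $\phi_{\alpha'}$ occurs in $H\phi_\alpha$, because $\ell^{[1]}$ is ample. These forms generate all the $\theta_\alpha$. Modulo these, the form $\theta_\tau\cdot\beta$ appears for every Schubert curve $\beta$, by Lemma \ref{pos}(i). It comes from $(S\ell_1,\ell_1)$ if $D\ge4$, and from $(S\ell_2,\ell_2)$ if $D=3$.

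Let $D=2$ and $X\ne\PP^2$. Take for $a=b$ a general real divisor class orthogonal to $\ell^{[1]}$. Then
\[
F(a,a,\ell^\theta)=(a\cdot a)(\ell,\pt)+\sum(a\cdot\beta)^2(\ell^{[1]}\cdot\beta)\,w_m ,
\]
and $a\cdot a<0$ by the Hodge index theorem. The $(-1)$-curves and the fibers of conic bundles are not proportional to the ample class $\ell^{[1]}$. So they all contribute, and they generate $H_2(X,\Z)$. For $X=\PP^2$ take $a=b=E$, which gives $9(\ell,\pt)-\sum(3d-2)d\,w_m$.

Finally, let $\theta=0$. By Theorem \ref{fold}(i) and (ii), the left side of \eqref{mi} is $O(\e)$ as $s\to0$. Hence $\sum p_j=1$.
\end{proof}

\begin{corollary}\label{aper}
\begin{enumerate}[(i)]
\item If $\theta\in\A$ and $\theta/2\pi$ is not integral, then $Q^\theta\ne0$, and so $\Phi$ is regular at $t^\theta$.
\item The Hessian of $f$ in the coordinates $y$ is positive definite on $\A/\R H$.
\end{enumerate}
\end{corollary}

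\begin{proof}
Part (i) is immediate from Lemmas \ref{cont} and \ref{master}. For (ii), let $\xi\in\A$ satisfy $\D_\xi^2f=0$ at $y^*$. Subtracting a multiple of $H$, we may assume $\D_\xi f=0$, and we must show $\xi=0$. Convexity gives $\D_\xi df=0$. The function $\D_\xi^2f$ has a minimum at $y^*$, so $\D_\xi^2df=0$ and $\D_\xi^4f\ge0$. Theorem \ref{fold}(iii) then forces $\D_\xi^4f=0$. Thus, in the coordinates $y$,
\[
f(y^*+i\sigma\xi)=O(\sigma^5),\qquad df(y^*+i\sigma\xi)=df(y^*)+O(\sigma^3).
\]
Take $\theta=\sigma\xi$ and $s=\sigma^{9/2}$, with $\sigma\downarrow0$. At the point $t^\theta-sH$ we have $|\e|\asymp\sigma^{9/4}$ and $\psi=(\psi,H)\ell^\theta+O(\sigma^{9/4})$. By \eqref{third}, the left side of \eqref{mi} is $O(\sigma^{9/4})$. Hence
\[
\sum p_j\big(1-e^{-sd_j}\cos\sigma k_j(\xi)\big)=o(\sigma^2).
\]
All terms are nonnegative, so every $k_j(\xi)$ vanishes, and $\xi=0$.
\end{proof}

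\subsection{Extraction of coefficients}\label{extr}

Put $z=(\tau,z_2,\dots,z_k)$, $z_1=0$, and $t(z)=\tau+\sum e^{z_i}\gamma_i$. Then
\[
\Phi_g(t(z))=\sum I_g(\m)e^{\m\cdot z}.
\]
For real $z$ the point $t(z)$ is positive, and $\varphi(z)=f(t(z))$ is convex and analytic.

Let $\varphi(z)=0$ and consider the point $z+i\zeta$, with $\zeta$ real. If some $|t_\alpha|$ is smaller there than at $z$, the point lies in $\Omega$ by Theorem \ref{fold}(iv). Otherwise $\zeta_i\equiv\theta_\alpha \pmod{2\pi}$ whenever $\phi_\alpha$ occurs in $\gamma_i$, where $\theta_\alpha=\arg t_\alpha$. By admissibility we can then choose $\theta\in\A$. So Corollary \ref{aper}(i) shows that $z$ is the only singular point on its torus.

In the same way, suppose that the Hessian of $\varphi$ vanishes on $\zeta$. By Theorem \ref{fold}(iv), so does the Hessian of each convex function $\log t_\alpha(z)$. Hence the $\zeta_i$ agree for all $\gamma_i$ containing a given $\phi_\alpha$, and $dy(\zeta)\in\A$. Corollary \ref{aper}(ii) gives $\zeta\in\R H$.

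By \eqref{poly} and the definition of $f$, a vector $\zeta$ is a recession direction of $\{\varphi\le0\}$ exactly when $\m\cdot\zeta$ is bounded above on the support of $I_0$. So $\mathcal C$ is the interior of the polar of this recession cone. The outer normals of $\{\varphi\le0\}$ fill an open cone, whence $\mathcal C\ne\emptyset$. For $\m\in\mathcal C$, the function $\m\cdot z$ attains its maximum on $\{\varphi\le0\}$ at a unique point $z(\m)$. This point depends analytically on $\m$, and the gradient of $\varphi$ there is $\m/d$.

Put $W_g=\D_H^3\Phi_g$ and $\kappa=T^{1/2}(\psi,H)^{-5/2}$, evaluated on $\e=0$. For $g=0$ and $b_0=1$, Theorem \ref{fold} gives a convergent expansion in powers of $\sqrt{-\varphi}$ near $z(\m)$,
\begin{equation}\label{puis}
W_g=b_g\,\kappa^{g-1}(-2\varphi)^{-(5g+1)/2}\big(1+O(\sqrt{-\varphi}\,)\big).
\end{equation}
We keep $g$ general for use in Section 5. Choose integral coordinates $z=(s,x)$, $x\in\C^r$, with $\D_s=\D_H$. Then $\varphi=s+\varphi(0,x)$.

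For $x$ in a complex neighborhood of $x(\m)$, the series $W_g$ in the variable $e^s$ has a single dominant singularity, of the form \eqref{puis}. By the transfer theorem \cite{FO}, its $d$th coefficient is
\[
\frac{b_g\,\kappa^{g-1}\,d^{(5g-1)/2}}{2^{(5g+1)/2}\,\Gamma(\frac{5g+1}2)}\;e^{d\varphi(0,x)}\big(1+O(d^{-1/2})\big),
\]
with a full expansion in $d^{-1/2}$ that is uniform in $x$. For $g=0$ only integral powers of $1/d$ occur, since the even powers of $\sqrt{-\varphi}$ are regular. On the rest of the torus $\re x=x(\m)$, the coefficient is exponentially smaller.

Now integrate over this torus by the saddle point method, as in \cite{BR}. Let $\Delta>0$ be the Hessian determinant of $\varphi(0,x)$, and put
\begin{equation}\label{hAB}
h=-\m\cdot z(\m),\qquad A=\frac{1}{2d\,(2\pi d)^{r/2}\sqrt\Delta},\qquad B=\sqrt2\,\kappa\,d^{5/2},
\end{equation}
with $\Delta$ and $\kappa$ taken at $z(\m)$. After division by $d^3$ we obtain
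\begin{equation}\label{final}
I_g(\m)=\mathsf t_g\,A\,B^{g-1}e^{h}\big(1+O(d^{-1/2})\big),\qquad
\mathsf t_g=\frac{2^{1-3g}\,b_g}{\Gamma(\frac{5g+1}{2})},
\end{equation}
together with the full expansion. All estimates are locally uniform in $\m/d$. Since $\mathsf t_0=2/\sqrt\pi$, Theorem \ref{main} is proved.\qed

\section{Large degree asymptotics in higher genus}

Define the constants in \eqref{final} by the Witten--Kontsevich intersection numbers
\[
b_g=\frac{\langle\tau_0^3\tau_2^{3g}\rangle_g}{(3g)!}\,.
\]
Their generating series is governed by the first Painlev\'e equation, and the resulting $\mathsf t_g$ are the constants in the asymptotics of rooted maps, cf.\ \cite{BC}, \cite{GLM}.

\begin{theorem}\label{high}
In the setting of Theorem \ref{main}, let $g\ge1$. Suppose that the big quantum cohomology of $X$ is generically semisimple and that $\Phi_g$ has nonnegative coefficients. Then \eqref{final} holds with the same functions $h,A,B$ and the same uniformity, and it extends to a full expansion in powers of $d^{-1/2}$.
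\end{theorem}

The proof uses the Givental--Teleman formula \cite{Gi}, \cite{Te}. This formula solves the Virasoro constraints and is equivalent to a topological recursion \cite{DOSS}; a topological recursion also appears in \cite{KZ}. The theory of semisimple cohomological field theories is also the tool used for the plane in \cite{GTX}. The main difficulty in general is that eigenvalues of $U$ may collide in $\Omega$ or on its boundary.

We recall the formula in the conventions of \cite{PPZ}. Let $U$ have distinct eigenvalues $u_i$ and orthonormal eigenvectors $\psi_i$, and put $\e_i=(\psi_i,1)$. Define $R=1+R_1z+\cdots$ and vectors $T_b$ by
\[
[R_{j+1},U]=(j+\mu)R_j,\qquad z\big(1-R^{-1}(z)\big)1=\sum_{b\ge2}T_bz^b .
\]
Then $W_g$ is a sum over stable graphs of genus $g$ with three legs, weighted by $1/|\mathrm{Aut}|$, whose vertices are labeled by indices $i$. A leg carries $R^{-1}(z)H$, and an edge carries $(1-R^{-1}(z)R^{-1}(z')^{\mathsf T})/(z+z')$. A vertex of genus $g'$ and label $i$ that receives $\psi_iz^{k_1},\dots,\psi_iz^{k_n}$ contributes
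\begin{equation}\label{vert}
\sum_{l\ge0}\frac{\e_i^{\,2-2g'-n-l}}{l!}\sum_{j_1,\dots,j_l\ge2}\langle\tau_{k_1}\cdots\tau_{k_n}\tau_{j_1}\cdots\tau_{j_l}\rangle_{g'}\prod_{\nu=1}^l(\psi_i,T_{j_\nu}).
\end{equation}
If the genus zero potential converges and is generically semisimple, then $\Phi_g$ converges near the large radius limit and is given there by this formula \cite{CI}.

The graph sum is invariant under permutations and sign changes of the $\psi_i$, so it is a rational function of $U$. Hence $W_g$ is meromorphic wherever $\Phi$ is holomorphic, with poles only on the {\em discriminant}, the locus where $U$ has a multiple eigenvalue. It is also meromorphic on $M$, where $\e=0$ is the only additional pole. Indeed, off the discriminant the other $\e_i$ do not vanish, by Step 2 of the proof of Theorem \ref{fold}.

\begin{lemma}\label{char}
Let $Z$ be a component of the discriminant in an open set where $\Phi$ is holomorphic. At a general point, the tangent space to $Z$ is closed under the quantum product.
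\end{lemma}

\begin{proof}
If the product is semisimple at a general point of $Z$, then the $u_i$ are local coordinates there, with idempotent coordinate fields. Locally $Z=\{u_i=u_j\}$, and the claim is clear.

Otherwise, let $x=0$ be a local equation of $Z$. Suppose that $a,b$ are vector fields tangent to $Z$ with $dx(a*b)\ne0$. The spectra of the quantum products form an analytic subspace $\mathcal L$ of the cotangent bundle. It is finite and flat over the base and generically reduced, hence reduced. It is Lagrangian, being the closure of the graphs of the $du_i$. The function $p\mapsto p(a*b)-p(a)p(b)$ vanishes on $\mathcal L$, so its Hamiltonian field is tangent to $\mathcal L$. This field is transversal to $x=0$. Thus $\mathcal L$ is locally the product of $\mathcal L\cap\{x=0\}$ and a disc, and this intersection is reduced. But then the product is semisimple at a general point of $Z$, a contradiction.
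\end{proof}

\begin{proof}[Proof of Theorem \ref{high}]
By Section \ref{extr}, it suffices to show that $W_g$ converges in $\Omega$, is regular at the points of Corollary \ref{aper}(i), and satisfies \eqref{puis}. Note first that $Y\operatorname{tr}U^j=ju^{j-1}$. So the eigenvalues other than $u$ are constant along the flow \eqref{evo}. Near positive points, and on $M$, this flow therefore preserves each component of the discriminant.

{\em Convergence in $\Omega$.} Define $f_g$ for $\Phi_g$ as $f$ was defined for $\Phi$. If $f_g>f$ somewhere, then there is a positive $t\in\Omega$ with $f_g(t)=0$. By Pringsheim's theorem, $t$ lies on the polar divisor of $W_g$. Hence so does a short piece of its backward trajectory. But $f_g<0$ on that piece, since $\psi$ is interior to $\K$. This is a contradiction.

{\em Regularity at $t^\theta$.} Let $Q^\theta\ne0$, and suppose that a polar component $Z$ passes through $t^\theta$. It misses $\Omega$. By \eqref{bdry}, its tangent cone lies in $\re s\le0$, and so equals $\{s=0\}$. Thus $Z$ is a branched cover of $\N^\theta$, with branches $s(w)=o(|w|)$. For general $w$ and small $\delta$, these branches are holomorphic on a ball of radius $c\delta$ around $\delta w$. By Cauchy's estimate, their gradients at the center tend to zero with $\delta$. So $\N^\theta$ is a limit of tangent spaces of $Z$, and by Lemma \ref{char} it is closed under the product. This means $Q^\theta=0$, again a contradiction.

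{\em The pole on $M$.} A component of the discriminant through $S^*$ contains the backward trajectory of $S^*$, which lies in $S(\Omega)$. So it is not polar. Also, $\e=0$ is not a component of the discriminant, because $Y\e\ne0$. We can therefore compute the pole at a general point of $\e=0$, where $R$ is holomorphic.

In \eqref{vert} we have $l\le3g'-3+n$, so the order of the pole is at most $5g'-5+2n$. This number is positive for every stable vertex, and its sum over the vertices of a graph is $5g+1$ minus the number of edges. Hence $\e^{5g+1}W_g$ is holomorphic on $M$. Its value on $\e=0$ comes from the graph without edges and equals
\[
b_g\,(\psi,H)^3(\psi,T_2)^{3g}.
\]
On $\e=0$, equation \eqref{dpsi} and the skew symmetry of $\mu$ give
\[
(\psi,T_2)=(\psi,R_11)=\sum_{u_i\ne u}\frac{\e_i\,(\psi,\mu\psi_i)}{u_i-u}=-Y\e=T.
\]
Substituting the formula for $\e^2$ from Theorem \ref{fold}(i), we obtain \eqref{puis}.
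\end{proof}

\begin{corollary}
Let $X$ be a del Pezzo surface. There are real analytic functions $h$, $A>0$, $B>0$ on its ample cone, homogeneous of degrees $1$, $-(b_2(X)+1)/2$ and $5/2$, such that for every $g\ge0$
\[
\frac{N_{g,\beta}}{(c_1\cdot\beta-1+g)!}=\mathsf t_g\,A(\beta)\,B(\beta)^{g-1}e^{h(\beta)}\big(1+O(d^{-1/2})\big),
\]
with a full expansion in powers of $d^{-1/2}$. This holds uniformly when $\beta/d$ stays in a compact subset of the ample cone.
\end{corollary}

\begin{proof}
The numbers $N_{g,\beta}$ are nonnegative, and the quantum cohomology is generically semisimple \cite{BM}. It remains to identify $\mathcal C$. All but finitely many classes in the support of $\Phi$ are nef, so $\mathcal C$ lies in the nef cone. An extremal ray of the nef cone defines a contraction of $X$ onto $\PP^2$ or $\PP^1$. In the first case, the support contains all multiples of the pull-back of a line. In the second case, the contraction factors through $\PP^1\times\PP^1$ or the plane blown up at one point, and the support contains the pull-backs of sections of arbitrarily large degree. So every extremal ray is a limiting direction of the support, and $\mathcal C$ is the ample cone.
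\end{proof}

The first constants are
\[
\mathsf t_0=\frac2{\sqrt\pi},\qquad \mathsf t_1=\frac1{24},\qquad \mathsf t_2=\frac7{4320\sqrt\pi}.
\]
For example, on every del Pezzo surface and in every ample direction,
\[
\frac{N_{0,\beta}\,N_{2,\beta}}{N_{1,\beta}^2}\longrightarrow\frac{28}{15\pi}\,.
\]

\end{document}
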